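# Exploring an unknown polygon with h holes is O(h)-competitive

Claude

*Autonomous unpublished manuscript*

**Abstract.** A robot with vision must see all of an unknown polygon with h holes. In 1991 Deng, Kameda and Papadimitriou conjectured that this can be done with a competitive ratio depending only on h. The best previous bound for general polygons was (h+O(1))!, and it required the holes to be marked with distinct colours. We prove the conjecture, with ratio O(h+1), no colours and no knowledge of h. If only the walls must be seen, the optimal ratio is Θ(h+1). For finding a hidden target, we show that lacking the map costs only a constant factor and an additive O(h).

## 1. Introduction

Let P be a compact connected planar region bounded by h+1 disjoint simple polygons, the *walls*. Two points *see* each other if the segment between them lies in P. A robot starts at s ∈ P with no map. It continuously learns which points it sees and which of them are wall points. Its cost is the distance it travels. We use the following notation.

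- d is geodesic distance in P, and |·| is length.
- v(p) is the distance from s to the nearest point that sees p.
- OPT is the length of a shortest closed tour from s that sees all of P.
- OPT_∂ ≤ OPT is the length of a shortest closed tour from s that sees all walls.

### Previous work

De Berg et al. [3] showed that a searcher above a 1.5D terrain can see any target p after travelling O(v(p)), and that no map is needed. Langetepe and Gans [11] improved the constant. In general polygons a bound of O(v(p)) is impossible even with a map. The central question there is how much the lack of a map costs.

- Without holes, exploration is 26.5-competitive (Hoffmann, Icking, Klein and Kriegel [9]).
- For *rectilinear* polygons with h holes, it is O(h)-competitive (Deng, Kameda and Papadimitriou [5]).
- Kalyanasundaram and Pruhs [10] treated searching and mapping among *convex* obstacles, with bounds linear in h for unrestricted aspect ratio.
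- Every exploration strategy has ratio Ω(√h) (Albers, Kursawe and Schuierer [1]).
- For general polygons, a competitive strategy for each h was conjectured in [4]. Georges, Hoffmann and Kriegel [8] obtained ratio (h+c₀)! when each hole has its own visible colour. They note that without colours the problem is open even for h = 1.

The recent constant-competitive algorithm for graph exploration [2] concerns a different benchmark. There the optimum must visit every vertex, whereas here it may look from afar.

### Results

**Theorem 1.** There is an absolute constant C with the following property. For every η > 0 there is a deterministic strategy, which does not know h, that sees every point p ∈ P after travelling at most

$$C\,\big(\mathrm{OPT}_\partial+(h+1)\,v(p)\big)+\eta .$$

The strategy sees all of P and returns to s with total length O(h+1)·OPT + η.

This proves the conjecture of [4]. The term η only pays for starting. It disappears if infinitesimal initial steps are allowed, as in [3].

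**Theorem 2.** Suppose that h is known and the task is to see all walls and return. The optimal competitive ratio against OPT_∂ is Θ(h+1), for both deterministic and randomized strategies.

The new part of Theorem 2 is the upper bound. Linear lower bounds for mapping go back to [10]; we include a short proof for our model.

For the third result, the searcher must see a hidden target p and then walk to it. The *search ratio* of a strategy is the supremum over p of its cost divided by d(s,p). Let σ\* be the best search ratio achievable in (P,s) with the map. Fleischer et al. [7] achieved O(σ\*) without a map when h = 0.

**Theorem 3.** There is a deterministic strategy, knowing neither P nor h, with search ratio O(σ\* + h).

### Idea of the proof

The robot grows a region bounded by axis-parallel curves, which we call gates. Each part of a gate advances at a speed proportional to its width.

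Suppose a gate cuts off a hole-free pocket containing an unseen point. Then the optimal tour must cross the gate, and we charge the advance to chords that the tour crosses. No chord is charged twice. The remaining gates form O(h+1) chains, each costing only O(R) within search radius R. The robot never needs to know which kind of gate it is advancing.

## 2. Gates, sweeps and cuts

The strategies run in phases. Sections 2–5 describe and analyse one phase, with parameters R > 0 and ρ ∈ {R, ∞}. Assume for now that s lies in the interior P° of P. A point is *seen* if the robot has seen it at any earlier time, including in earlier phases. The seen set is closed.

Let B = s + [−4R, 4R]². The robot maintains a closed region A ⊂ P ∩ B. Initially A is the largest axis-parallel square centred at s in P ∩ B. It grows by the addition of polygonal discs Z whose interiors miss A and whose edges are axis-parallel or lie on walls. The robot walks around the initial square and around every Z. Thus A is seen and ∂A has been traversed, so

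> **(1)** every point that sees a point of A has been seen.

Put U = P° ∖ A. Trace the boundary of each component of U and delete the wall points. The resulting axis-parallel curves are the **gates**. A gate is either an open arc with both ends on walls or a closed curve.

The maximal segments of a gate are its **pieces**. Each has length at most 8R. A corner is **convex** if U has angle 270° there, and **concave** if U has angle 90°. A point where two opposite quadrants of A touch counts as two concave corners. A piece is **interior** if both its ends are corners.

Set K = 21. A gate G is:

- **regular** if it is an arc with at most K pieces and only convex corners;
- **live** if some unseen point is joined to G by a path in U of length less than ρ;
- **simple** if it is an arc, and the adjacent component of U is simply connected and has no other gate. That component is the **pocket** of G.

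The robot can decide liveness. It checks whether a path of length less than ρ through seen points of U leads from G to a non-wall boundary point of the seen set. While a gate is unaltered, it cannot change from non-live to live, and its simplicity does not change. Simplicity is used only in the analysis.

Each disc Z is attached along a piece e. A **collision** is a component of Z ∩ A ∩ P° other than the one containing e.

### Sweeps

Choose coordinates so that e = {0} × (0,a), with U on the right. The ray from (0,y) has free length

$$\lambda(y)=\sup\{x:(0,x)\times\{y\}\subset U\}.$$

This function is positive, piecewise linear and lower semicontinuous. The robot knows it, having walked along e.

A **bundle** at depth x is a component I of {y : λ(y) > x}, regarded as the segment {x} × I. Under inclusion of intervals, the bundles form a rooted tree with finitely many branches. Length in this tree is measured by depth.

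A sweep is specified by a measure ν on [0,a], consisting of a multiple of length plus atoms at the endpoints. Write ‖ν‖ for its total mass. The **weight** ν(I) of a bundle is the measure of its closure.

*Each bundle advances at speed equal to its weight for one unit of time, stopping early if it reaches ∂B.*

Formally, the clock of a bundle at depth x is ∫₀ˣ dt/ν(I_t), where I_t is its ancestor at depth t and 1/0 = ∞. Each ray is followed until it ends, reaches ∂B, or its clock would exceed 1. The disc Z is the closure of the swept set. The bundles at which the sweep stops are its **fronts**. If e lies on ∂B, nothing moves and e is its own front.

We need three properties.

**Size.** The bundles present at any one clock time have total weight at most ‖ν‖. Hence the traversed tree has length T ≤ ‖ν‖. The stopping depth, as a function of y extended by zero, has total variation 2T. So Z has perimeter at most 2|e| + 2‖ν‖, and its horizontal edges have total length at most 2‖ν‖. The total gate length grows by at most 2‖ν‖.

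**Shape.** Neighbouring rays stop at different depths only if a wall or A intervenes. So every horizontal edge of Z starts at an end of e, at a wall, or on A. Each component of ∂Z ∩ U is therefore a horizontal segment, or a front with at most one horizontal segment attached at each end by a convex corner.

Suppose that e has no concave end and there is no collision. Then each such horizontal segment either prolongs a neighbouring piece of e or starts at a wall. In the latter case we call it a **window**. A window is always an end piece of its gate.

**Credit.** Let f be a front whose clock has reached 1. Its **credit** is the measure on its path of ancestors J with density ν(f)/ν(J) per unit depth. This measure has mass ν(f). The fronts below J have total weight at most ν(J), so

> **(2)** the credits of one sweep sum to at most the length measure on its tree.

A front keeps its credit when it is later prolonged, translated forward, or shortened.

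### Cuts

Take six consecutive pieces, all with two convex ends, and an axis-parallel box Q ⊂ B containing them. Translate the first piece into U until the closed segment touches a wall or A, or reaches ∂Q. Add the swept rectangle to A. If nothing was touched, do the same with the next piece, and so on. Stop at the first touch.

A touch must occur, because six consecutive pieces cannot all lie on the boundary of a rectangle. The cost and the increase in gate length are O(perimeter of Q).

If there is no collision, the touch is with a wall. The gate is then split at one of the six pieces, no corner is created, and the number of interior pieces decreases.

## 3. Advancing a regular gate

Let ε ≤ 1/56 be a small absolute constant, fixed below. A **step** on a regular gate G has three stages, which concern only the gates descending from G. The step is abandoned as soon as a disc with a collision has been added.

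**Stage 1.** While some gate has at least eight pieces, cut it, taking Q to be the bounding box of G.

**Stage 2.** Treat each resulting gate F as follows. Put L = |F|. Sweep its at most seven pieces in order, each as prolonged by the preceding sweep. Use ε times length, plus atoms εL at both ends.

**Stage 3.** Each resulting gate F′ consists of possibly prolonged fronts, of total length m, and at most two windows, of total length w. If w > m, call F′ **minor**.

Otherwise put δ = εm/2. Call the gate containing the fronts of F′ the *main gate*. At each end of it that is a window, do the following.

1. Sweep the window, with a single atom δ at its corner.
2. If the main gate now ends in a new window, repeat.
3. If a window remains after six sweeps, cut the six new fronts within their bounding box.

The final main gate is **major**. All gates split off from it are **minor**.

The gates left by a collision-free step are the **children** of G.

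**Lemma 4.** For suitable absolute constants ε, β > 0, a step on G costs O(|G|). If it is collision-free, then:

- (a) the children are regular and have total length O(|G|);
- (b) the minor children have total length at most |G|/2;
- (c) every piece of a major child G′ lies on ∂B or has credit of mass at least β|G′|.

*Proof.* The implicit constants in this proof do not depend on ε.

Stage 1 makes at most K cuts. It costs O(|G|) and leaves gates of total length O(|G|).

In Stage 2, by induction, each swept piece has length at most 2L and each sweep has ‖ν‖ ≤ 4εL. The windows arising from F therefore have total length at most 56εL. All gates arising from F together have length at most 2L.

Consider a front of F′ that is not on ∂B. If its bundle reaches an end of the swept piece, its credit has mass at least εL ≥ εm/2. Otherwise it is the only front of F′ and was not prolonged, so its credit has mass εm. In both cases the mass is at least δ.

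A front added to the main gate in Stage 3 carries the atom δ. So it too has credit of mass δ or lies on ∂B. At the end of Stage 3 the main gate has no window, because a cut separates off the last one.

At either end, the six new fronts have total length at most w + 12δ. Hence all gates arising from F′ have total length m + O(w+δ). Length m of this stays in the main gate. So the main gate has length O(m), which proves (c), and the gates split off have total length O(w+δ).

A gate with w > m has length at most 2w. Summing, the minor children have total length O(ε|G|). Choose ε to make this at most |G|/2.

No concave corner is created, and no gate ever has more than 7 + 7 + 7 = K pieces. This proves (a).

Finally, G and the boundaries of the added discs form a connected network of length O(|G|). Each of Stages 2 and 3 is carried out during one tour of the current network, spending O(|F|) or O(|F′|) on each gate treated. ∎

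## 4. One phase

### Repairs

Let z be a point on an irregular gate. Within K+1 pieces of z in either direction, the robot finds one of the following three situations.

- *A concave corner between pieces e and e′.* The robot performs a **fill**: it sweeps e with a single atom |e′| at this corner. The bundle at the corner runs along the whole of e′.
- *Six consecutive pieces with convex ends.* The robot cuts them with Q = B.
- *The gate is a rectangle with four convex corners.* The robot applies the cut procedure to its four sides with Q = B. Either something is touched or the gate becomes ∂B.

Each of these is a **repair** and costs O(R).

Steps and repairs are **actions**. An action is **exceptional** if it is a repair or a step with a collision. Each action is performed as a closed walk that also covers every regular gate it creates. Altered gates count as newly created.

An action with j collisions destroys at most j+1 old gates. It creates O(j+1) regular gates that are not already accounted for by Lemma 4 or by the boundaries of its discs. So an exceptional action costs O((j+1)R), and a collision-free step costs O(|G|). The **work** is the total length of the action walks.

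### Scheduling

To control travel between actions we split pending work into portions of bounded size, in the spirit of Duncan, Kobourov and Kumar [6]. A **job** is a walk of length at most R. We maintain the invariant that *every live regular gate is covered by the pending jobs*. Initially, the boundary of the first square is cut into O(1) jobs.

While some point z of a live gate can be reached from s by a path of length less than R through seen points, the robot goes to z and does the following.

- If the gate is irregular, it repairs the gate and cuts the repair walk into jobs.
- If the gate is regular, it makes a **pass**. It removes a job through z from the list and follows that job from its start. Whenever it stands on the closure of a live regular gate, it performs a step on that gate and inserts the step's walk at the front of the remaining job. The pass ends when the job is exhausted or the work done in the pass reaches R. Any remainder is cut into jobs.

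The robot then retraces its way to s. The phase ends when no such z exists.

The invariant is preserved. New regular gates are covered by the inserted walks, and every live regular gate met on the consumed part of a job is stepped.

Before each step, the work done in the current pass is less than R. Hence

> **(3)** every stepped gate has distance less than 3R from s, and lies entirely within distance D = (3+8K)R of s.

**Lemma 5.** The length travelled in a phase is O(work + R + R·(number of repairs)).

*Proof.* A pass with work w costs O(R+w) and consumes one job. It creates jobs only if w ≥ R, and then at most 3w/R of them. A repair with work w costs O(R+w) and creates at most 1 + w/R jobs. Summing over all passes and repairs gives the bound. ∎

**Lemma 6.** When the phase ends, every p with d(s,p) < R is seen. If ρ = ∞, so is every p with v(p) < R.

*Proof.* The unseen set is relatively open, so it suffices to consider curves in P°.

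Suppose a curve of length less than R leads from s to an unseen point. Let q be its first point in the closure of the unseen set. By (1), q ∉ A. The last point of A before q lies on a live gate and is reached through seen points. So the phase has not ended.

Now let ρ = ∞, and suppose an unseen p is visible from a point q with d(s,q) < R. By (1), the segment qp misses A. After a small perturbation, p and q lie in the same component of U. A curve of length less than R from s to q is entirely seen, by the first part. It last leaves A through a live gate, so again the phase has not ended. ∎

## 5. The cost of a phase

All bounds in this section hold after any finite number of actions. Termination is proved at the end.

### 5.1 Exceptional actions

**Lemma 7.** There are at most 2h collisions and O(h+1) exceptional actions. At any time there are at most 2h non-simple arc gates.

*Proof.* Call a component of U a *void* if it is a disc bounded by a closed gate. A void is entirely seen, so no repair takes place in it. Neither does any other operation, since the other operations use pieces without concave ends.

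It follows that each component of a contact set Z ∩ A ∩ P° is a point or an arc. Also Z ∩ P° is contractible. So after J collisions, A ∩ P° has Euler characteristic 1 − J.

For a component V of U, let g(V) be its number of arc gates and b(V) its first Betti number. Put c(V) = g(V) + b(V) − 1. Gluing the components of U to A ∩ P° along the gates gives P°, which has Euler characteristic 1 − h. Therefore

$$\sum_V c(V)=h-J .$$

Only voids have negative c(V), and for them c(V) = −1. With N voids, this gives J ≤ h + N.

Next count concave corners. There are none initially. By the shape property, a new one can appear only at an end of a contact component. A collision thus creates at most two. For the component containing the base e:

- At a convex end or wall end of e, no concave corner appears.
- In a fill, the chosen corner disappears and the contact runs along all of e′. If the far end of e′ is a wall point or a convex corner, no corner remains there.
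- If the far end of e′, or the other end of e, is concave, that old corner disappears too. It pays for the at most one new corner on its side.

So, apart from collisions, each fill removes at least one concave corner, and other operations add none.

Every void has at least four concave corners. After F fills we therefore have 4N + F ≤ 2J. Together with J ≤ h + N, this gives J ≤ 2h and F ≤ 4h.

A non-simple arc gate borders a component with c(V) ≥ 1, and such a component has g(V) ≤ 2c(V). The number of these gates is thus at most 2(h − J + N) ≤ 2h.

It remains to count the collision-free repairs that are not fills. Let κ be the number of interior pieces on irregular gates. Initially κ = O(1), and collision-free steps leave it unchanged.

A fill or an action with collisions increases κ by O(j+1), where j is its number of collisions. Indeed, its last disc alters at most j+1 gates, of which the regular ones have at most K pieces each. It attaches to them at most 2(j+1) new chains of at most three pieces each. All its other new gates are regular.

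The total increase of κ is therefore O(h). Every remaining repair decreases κ, except one that turns a rectangle into ∂B, which happens at most once. ∎

In particular, the exceptional actions have total work O((h+1)R).

### 5.2 Credit forces travel

A **chord** is a maximal open horizontal or vertical segment in P°.

**Lemma 8.** A step on a simple gate G is collision-free, and all its children are simple. In each of its sweeps:

- (a) the bundles traversed at positive depth lie on distinct chords, all disjoint from A before the sweep;
- (b) if such a bundle supports the credit of a piece f of a child, then every curve from s or from the closure of G to the closure of f meets the closure of that chord.

*Proof.* We use induction over the added discs. Let e be a piece of a simple gate Γ with only convex corners, and let V be its pocket. We claim:

> (∗) No axis-parallel path through V with at most one bend joins two points of Γ.

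Since V is simply connected, such a path and a subarc of Γ would bound a rectilinear polygon inside V. All corners of Γ have angle 270° in V, so this polygon would have at most three angles of 90°. But every rectilinear polygon has at least four.

Suppose a point q of Γ outside the closure of e lay in the closure of the union of the rays from e. A ray passing near q would either hit Γ or could be turned through a right angle to hit it. This contradicts (∗). So there is no collision.

The new gates are disjoint wall-to-wall arcs in the disc V, slightly extended across Γ. Each has A on one side, so each is simple.

By (∗), the maximal segment of V containing a bundle has no end on Γ. It is therefore a chord γ of P that misses A. If two bundles lay on γ, then a ray to each, together with e and γ, would bound a rectangle. Its interior lies in V by simple connectivity, so the two bundles coincide. This proves (a).

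The chord γ splits V into two parts, one of which is bounded only by γ and walls. So γ separates P°, with A ∩ P° on the other side. A ray to a later front crosses γ exactly once. Prolonging that front or translating it forward never crosses γ. This proves (b). ∎

A credit has density at most 1, so its chords span a range of depths at least as large as its mass. With Lemma 4(c) this gives:

> **(4)** If G is simple and G′ is a major child, every curve from the closure of G to a point of the closure of G′ off ∂B has length at least β|G′|.

### 5.3 Non-simple gates

**Lemma 9.** The non-simple gates that undergo collision-free steps have total length O((h+1)R).

*Proof.* Such a gate has a non-simple child. Otherwise its component of U would be a disc, made of the swept regions and the children's pockets, with no other gate.

Form a forest on the non-simple arc gates by joining each such gate to its non-simple children. A leaf either still exists or was destroyed by an exceptional action. By Lemma 7 there are O(h+1) leaves. So the gates in question split into O(h+1) chains G₁, …, G_k in which G_{i+1} is the only non-simple child of G_i. It suffices to show that each chain has total length O(R).

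Let Ω_i be the union of the regions added in the step on G_i and the pockets of its simple children. Within P°, it can be entered or left only through G_i or G_{i+1}. Put a_i = β|G_{i+1}| if G_{i+1} is major, and a_i = 0 otherwise.

Add to Ω_i a thin collar behind G_{i+1}. The result is a disc with G_i on its boundary, since it is built by attaching discs along arcs. Regard the rest of its boundary as walls. Then G_i is simple in this domain, and the proofs of Lemma 8 and (4) apply. So a curve crossing Ω_i between G_i and G_{i+1}, inside the interior of B, has length at least a_i.

By (3), each G_j is reached from s by a curve in P° of length less than 3R. This curve stays in the interior of B. It crosses either all Ω_i with i < j or all Ω_i with i ≥ j. Hence, for every j,

$$\sum_{i<j}a_i<3R\qquad\text{or}\qquad\sum_{i\ge j}a_i<3R .$$

Take the largest j satisfying the first inequality. If j < k, then j+1 satisfies the second. Every single a_i is O(R), so Σa_i = O(R).

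By Lemma 4(b), |G_{i+1}| ≤ |G_i|/2 + a_i/β. Since |G₁| ≤ 8KR, it follows that Σ|G_i| = O(R). ∎

### 5.4 Simple gates

**Proposition 10.** Let X ⊂ P be a connected finite union of curves that contains s and meets the closure of every simple gate stepped in the phase. Then the phase terminates and has length O(|X| + (h+1)R).

*Proof.* Let 𝒮 be the set of simple gates that are stepped. By Lemmas 4, 5, 7 and 9, it suffices to bound their total length. They are of four types.

**(i) Gates that are not children of a member of 𝒮.** These were created initially, by an exceptional action, or by a step on a non-simple gate. The creating walks cover them, so their total length is O((h+1)R).

**(ii) Minor children of members of 𝒮.** Those of any one parent have total length at most half that of the parent.

**(iii) Major children of members of 𝒮 with no piece on ∂B.** We use a two-direction form of Crofton's formula. Measure a set of vertical chords by integrating over x the number of its chords at abscissa x, and do likewise for horizontal chords. On all but finitely many lines, distinct chords have disjoint closures. So the chords whose closures meet X have total measure at most 2|X|.

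A chord swept in a step on a simple gate misses A before the sweep and meets A afterwards. It is therefore used in only one such sweep. By (2) and Lemma 8(a), the credits from all these steps sum to at most the chord measure.

Let G′ be of type (iii). Then X meets the closure of one of its pieces. By Lemma 8(b), X meets every closed chord in that piece's credit, which has mass at least β|G′|. Distinct gates use the credits of distinct fronts. So the gates of type (iii) have total length at most 2|X|/β.

**(iv) Major children of members of 𝒮 with a piece on ∂B.** By (3), such a gate G′ has length at least R, and its nearest point to s is not on ∂B. A shortest path to that point crosses the parent G. So (4) gives

$$d(s,G')\ge d(s,G)+\beta R .$$

Distance from s never decreases from a simple gate to its children. By (3), any line of descent in 𝒮 therefore contains at most 3/β gates of type (iv).

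Now let S_k be the total length of the gates in 𝒮 whose line of descent in 𝒮, including the gate itself, has exactly k gates of type (iv). Put S₋₁ = 0. The bounds above, with Lemma 4(a) for type (iv), give

$$S_k\le O\big((h+1)R\big)+\tfrac12 S_k+2|X|/\beta+O(S_{k-1}).$$

Since k ≤ 3/β, an absolute constant, we obtain ΣS_k = O(|X| + (h+1)R).

For termination, note that a sufficiently short arc gate cuts off a tiny region bounded by the gate and at most two edges of P. This region cannot contain the initial square, so it is the gate's component of U. Every point in it sees the gate, so the gate is not live. The lengths of stepped gates thus have a positive lower bound. Their sum is bounded, so there are finitely many steps. By Lemma 7 there are finitely many repairs, and every pass performs a step. ∎

## 6. Proofs of the upper bounds

**Starting.** Choose a square centred at s, of half-side R₀, so small that it meets only those edges of P that contain s, and R₀ ≤ η/100. Walk around its intersection with P. This reveals everything visible from that intersection, so every remaining point has v(p) ≥ R₀.

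Move to a point of P° within distance R₀/2 of s, and use it as s from now on. This changes the bounds only by constant factors. Run phases with R = R₀, 2R₀, 4R₀, …. Each phase starts with a fresh region A but remembers what has been seen.

The next lemma adapts a standard fact about simple polygons.

**Lemma 11.** The pocket of a live simple gate has an unseen wall point on its boundary. Every point that sees an unseen point of the closed pocket lies in the closed pocket.

*Proof.* By (1), a sight line from an unseen point cannot meet the closure of the gate. This gives the second statement.

Let p be an unseen point of the pocket. The set Vis(p) of points that see p lies in the closed pocket. Its boundary relative to P consists of wall-to-wall segments collinear with p. Each of these separates P, because the gate is simple.

The robot's trajectory is connected and misses Vis(p), so it lies beyond one such segment. Extend the line of that segment backwards through p to the first wall point p′. A sight line from p′ to a point beyond the segment would run along this line, and p would then see that point too. So p′ is unseen. ∎

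### Proof of Theorem 1

Use ρ = ∞. Let W be a tour of length OPT_∂ that sees all walls. Fix a phase R, and put

$$N_R=\{x: R/4\le d(s,x)\le D+R\}.$$

Let ℓ_R be the length that W travels inside N_R.

Consider the maximal subarcs of W in N_R that contain a point at distance between R/2 and D from s. Each has length at least R/4. Join each to s by a shortest path, and let X be the union of s, these subarcs and these paths. Then |X| = O(ℓ_R).

We check that X meets the closure of every simple gate G stepped in this phase. By Lemma 11, W contains a point w of the closed pocket that sees a currently unseen wall point. By Lemma 6 for the preceding phase, or by the starting walk, d(s,w) ≥ R/2.

Follow W backwards from w to the closure of G, which lies within distance D of s. On the way, W passes a point of the closed pocket at distance between R/2 and D from s. This point belongs to X. Since X is connected and contains s, it meets the closure of G.

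By Proposition 10, the phase costs O(ℓ_R + (h+1)R). Each point lies in O(1) of the sets N_R, so Σℓ_R = O(OPT_∂). All phases up to R therefore cost

$$O\big(\mathrm{OPT}_\partial+(h+1)R\big).$$

By Lemma 6, p is seen by the end of the first phase with R > v(p). This proves the first claim.

For exploration, the robot stops after the first phase at whose end all of P is seen. It recognizes this because the seen set then has only wall points on its boundary. Since OPT_∂ ≤ OPT and v(p) ≤ OPT for all p, the second claim follows. ∎

### Upper bound in Theorem 2

Every wall point p has v(p) ≤ OPT_∂. Run the same strategy, and stop once h+1 complete boundary polygons have been seen. The cost is O(h+1)·OPT_∂ + η. ∎

### Proof of Theorem 3

If the target is visible from the original starting point, walk to it. Otherwise its distance is at least R₀, so the cost of starting is absorbed. Run the phases with ρ = R.

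By (3), each simple gate stepped in phase R has an unseen point in its pocket within distance D + R of s. A search path with ratio at most 2σ\* sees all such points within length O(σ\*R). Join this initial part of the path to s. By Lemma 11, the result is a valid set X for Proposition 10. So the phase costs O((σ\* + h)R).

By Lemma 6, a target at distance t is seen by the end of a phase with R = O(t). The total travel until then is O((σ\* + h)t). Walking to the target costs at most the distance already travelled plus t. ∎

## 7. The lower bound in Theorem 2

We use the fact, also noted in [8], that with holes one can see all walls without seeing the whole interior.

A *room* is the rectangle [−7,7] × [0,10] with three obstacles. One is the triangle with vertices (−5,0), (5,0) and (0,1). The other two are very thin rhombi with long diagonals {±2} × [4,6].

The corner (7,0) sees:

- the right wall and the right half of the ceiling;
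- the upper right side of the triangle;
- the right-hand sides of both rhombi.

Indeed, on the line x = 2 its sight lines to the left rhombus have height at most about 10/3 < 4. Those to the right half of the ceiling have height at least 50/7 > 6. By symmetry, the two bottom corners together see all walls of the room above the floor.

On the other hand, the point p = (0,8) sees no floor point (u,0). For |u| < 5 the triangle blocks the view, and for 4 < |u| ≤ 7 a rhombus does. By compactness, there is a constant γ > 0 such that no point of the room at height at most γ sees a point within distance γ of p.

Let h ≥ 4 and m = ⌊(h−1)/3⌋. Place m rooms at horizontal offsets 0, 15, …, 15(m−1), opening onto the corridor [−7, 15m−8] × [−1,0]. The start s lies in the corridor. In one uniformly random room, add a tiny hole within distance γ of its point p. Add at most two tiny holes in the corridor to make exactly h holes. Finally, compress the x-axis by the factor 1/m, which preserves visibility.

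A tour that walks around the corridor and around the extra holes sees every wall. So OPT_∂ = O(1).

An online strategy cannot tell whether a room is the special one until it climbs above height γ in that room, and it must do so in the special room. To change rooms it must descend to height 0. Every deterministic strategy therefore travels at least γ(m+1)/2 in expectation. By averaging, every randomized strategy has expected cost Ω(h) on some instance. Scaling up the construction makes any additive constant negligible. ∎

## 8. What remains open

The constants are very large, and we have not tried to reduce them. The linear dependence on h is optimal for seeing all walls. For seeing the whole interior, this paper does not close the gap between O(h) and the lower bound Ω(√h) of [1]. The proof is planar and does not address the three-dimensional questions raised in [3].
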